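# Quasistatic brittle fracture in linearized elasticity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence of quasistatic crack evolutions for the Francfort–Marigo model in linearized elasticity in every dimension, with no restriction on the crack geometry and no a priori bound on the displacement. This was known only in the plane. The main tool is a logarithmic Korn inequality. It also yields the jump transfer lemma and a sharp piecewise Korn inequality in $GSBD^p$ in every dimension.

## 1. Introduction

### Previous results

Francfort and Marigo [FM] modelled crack growth in a linearly elastic body by three principles: irreversibility, global minimality and energy balance. Existence of such evolutions has been proved in the following cases.

- **Scalar displacements:** Dal Maso–Toader [DT], in the plane with boundedly many crack components, and Francfort–Larsen [FL] in general.
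- **Energies controlling the full gradient:** Dal Maso–Francfort–Toader [DFT].
- **Planar linearized elasticity:** Chambolle [Ch], with boundedly many components, and Friedrich–Solombrino [FS] in general.

For $d\ge3$, Chambolle and Crismale solved the static problem [CC2, CC3]. To my knowledge the evolution problem has remained open; see the introductions of [FS] and of the recent paper [CF].

The obstacle is the jump transfer lemma of [FL]. Its proof uses the coarea formula, which requires control of the full gradient. In the plane, [FS] obtain this control by sharpening Friedrich's piecewise Korn inequality [Fr]. That inequality has also been known only for $d=2$.

### New results

Let $d\ge2$, $1<p<\infty$ and $\mathcal H=\mathcal H^{d-1}$. A *crack* is a countably $\mathcal H$-rectifiable Borel set of finite measure. Inclusions between cracks are understood up to $\mathcal H$-null sets. For $u\in GSBD^p$ (see [DM]), $e(u)\in L^p$ is the strain, and the jump set $J_u$ is a crack.

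Let $\Omega\subset\Omega'\subset\mathbb R^d$ be bounded Lipschitz domains. As usual, a Dirichlet datum $g\in W^{1,p}(\Omega';\mathbb R^d)$ is imposed on $\Omega'\cap\partial\Omega$ through
$$\mathcal A(g)=\{v\in GSBD^p(\Omega'):\ v=g\text{ a.e. in }\Omega'\setminus\Omega\}.$$

Let $W:\Omega\times\mathbb R^{d\times d}_{\rm sym}\to[0,\infty)$ be a Carathéodory function. Assume that $W(x,\cdot)$ is $C^1$ and symmetric quasiconvex (for instance convex), and that
$$C^{-1}|\xi|^p-C\le W(x,\xi)\le C(1+|\xi|^p),\qquad |D_\xi W(x,\xi)|\le C(1+|\xi|^{p-1}).$$
Put $E(v)=\int_\Omega W(x,e(v))\,dx$. The main example is $d=3$, $p=2$ and $W=\frac12\mathbb C(x)\xi:\xi$.

**Theorem 1 (existence).** Let $g\in W^{1,1}(0,T;W^{1,p}(\Omega';\mathbb R^d))$, and let $\Gamma_0\subset\Omega'\cap\overline\Omega$ be a crack. Then $E(v)+\mathcal H(J_v\setminus\Gamma_0)$ has a minimizer in $\mathcal A(g(0))$. For each minimizer $u^0$ there are displacements $u(t)\in\mathcal A(g(t))$ with $u(0)=u^0$, and cracks $\Gamma(t)\subset\Omega'\cap\overline\Omega$, such that for every $t\in[0,T]$:

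1. *Irreversibility.* $\Gamma(t)$ is the smallest crack containing $\Gamma_0$ and $J_{u(s)}$ for all $s\le t$.
2. *Global minimality.* $E(u(t))\le E(v)+\mathcal H(J_v\setminus\Gamma(t))$ for all $v\in\mathcal A(g(t))$.
3. *Energy balance.* The energy $\mathcal E(t)=E(u(t))+\mathcal H(\Gamma(t))$ satisfies
$$\mathcal E(t)=\mathcal E(0)+\int_0^t\!\!\int_\Omega D_\xi W(x,e(u(s))):e(\dot g(s))\,dx\,ds .$$

Moreover, every sequence of time-discrete solutions with vanishing step (Section 5) has a subsequence whose bulk and surface energies converge, at every time, to those of such an evolution.

Call a sequence $(u_n)$ *bounded* if $\sup_n(\|e(u_n)\|_p+\mathcal H(J_{u_n}))<\infty$.

**Theorem 2 (jump transfer).** Let $(u_n)\subset GSBD^p(\Omega')$ be bounded, with $J_{u_n}\subset\overline\Omega$ and $u_n\to u\in GSBD^p(\Omega')$ in measure. For every $g\in W^{1,p}(\Omega';\mathbb R^d)$ and $\phi\in\mathcal A(g)$ there are $\phi_n\in\mathcal A(g)$ with
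$$|\{\phi_n\ne\phi\}|+\|e(\phi_n)-e(\phi)\|_p+\mathcal H\big((J_{\phi_n}\setminus J_{u_n})\setminus(J_\phi\setminus J_u)\big)\to0 .$$

A *rigid motion* is an affine map with skew-symmetric gradient.

**Theorem 3 (sharp piecewise Korn inequality).** Let $0<\theta<1$, $u\in GSBD^p(\Omega)$ and $m=\mathcal H(J_u)+\mathcal H(\partial\Omega)$. There are a Caccioppoli partition $(P_j)$ of $\Omega$ and rigid motions $a_j$ such that $v=u-\sum_ja_j\chi_{P_j}$ lies in $BV\cap L^\infty$ and
$$\mathcal H\Big(\Omega\cap\bigcup_j\partial^*P_j\setminus J_u\Big)\le\theta m,\qquad m\|v\|_\infty+|Dv|(\Omega)\le C(\Omega,p,\theta)\,\|e(u)\|_p .$$

### Method

Our limit passage resembles the one used by Davoli, Kružík and Pelech [DKP] for large-strain damage. There, the limit state cannot be used as a competitor in the discrete problems. They replace it by a truncation whose extra cost vanishes. Testing discrete minimality with this truncation turns weak convergence into convergence of energies at every time. They handle nonconvexity by choosing, at each time, a subsequence that maximizes the power, a device going back to [DFT, FMi].

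For fracture, the missing step is a truncation of vanishing cost. We need a level set of $|u|$ that lies almost entirely in $J_u$. By planar slicing, Friedrich [Fr, Theorem 2.9] bounded the average area of the level sets in each dyadic range of levels. Theorem 4 below bounds the *sum over all dyadic ranges* by the same quantity. Among many ranges, one is therefore almost free.

## 2. Tools from the literature

We write $F^1$ and $F^0$ for the points of density one and zero of $F$, and $\partial^*F$ for its essential boundary. Standard facts on $BV$, rectifiable sets and Caccioppoli partitions are taken from [AFP].

The space $GSBD^p$ is a vector space. If $v,w\in GSBD^p$ and $F$ has finite perimeter, then $v\chi_F+w\chi_{F^c}\in GSBD^p$. Its strain is $e(v)\chi_F+e(w)\chi_{F^c}$, and its jump set lies in $\partial^*F\cup(J_v\cap F^1)\cup(J_w\cap F^0)$.

Let $U$ be a bounded Lipschitz domain. We use the following results.

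**(A) Planar piecewise Korn inequality** [Fr]. If $d=2$ and $u\in GSBD^p(U)$, there are a Caccioppoli partition $(P_j)$ and skew matrices $A_j$ with
$$\sum_j\mathcal H^1(\partial^*P_j)\le C(1+\mathcal H^1(J_u)),\qquad \sum_j\int_{P_j}|\nabla u-A_j|\le C\|e(u)\|_p .$$
For $p\ge2$ this follows from [Fr, Theorem 2.1]. For $p<2$ we rely on the extension in [Fr, Remark 5.6], also stated in [FLS, Proposition 3.8].

**(B) Density** [CC1, Theorem 1.1]. For $u\in GSBD^p(U)$ there are relatively closed cracks $S_k\subset U$ and $u_k\in W^{1,\infty}(U\setminus S_k)$ such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\mathcal H(S_k\triangle J_u)\to0$.

**(C) Compactness** [CC3, Theorem 1.1]. Given a bounded sequence in $GSBD^p(U)$, there are a subsequence, a Caccioppoli partition $(P_j)$, rigid motions $a_n^j$ and $u\in GSBD^p(U)$ such that $e(u_n)\rightharpoonup e(u)$ in $L^p$ and
$$u_n-a_n^j\to u\ \text{ a.e. in }P_j,\qquad |a_n^i-a_n^j|\to\infty\ \text{ a.e. for }i\ne j. \tag{2.1}$$

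**(D) Semicontinuity.** If $(u_n)\subset GSBD^p(\Omega)$ is bounded and $e(u_n)\rightharpoonup e(u)$ in $L^p$, then $E(u)\le\liminf E(u_n)$. This follows from [CC3, Theorem 1.2], applied with an arbitrarily small constant surface density. For convex $W$ it is elementary.

**(E) Small jump sets** [CCS, Theorem 4.1]. For $u\in GSBD^p(U)$ there is $v\in W^{1,p}(U)$ with
$$|\{v\ne u\}|\le C\,\mathcal H(J_u)^{d/(d-1)},\qquad \|e(v)\|_p\le C\|e(u)\|_p .$$
The constant is invariant under similarities of $U$.

## 3. A logarithmic Korn inequality

Let $Q=(-1,1)^d$.

**Theorem 4.** Let $S\subset Q$ be a relatively closed crack and let $u\in W^{1,\infty}(Q\setminus S;\mathbb R^d)$. For every $\alpha>0$,
$$\int_Q\frac{|\nabla u|}{\alpha+|u|}\,dx\le C(d,p)\Big(1+\mathcal H(S)+\frac{\|e(u)\|_p}{\alpha}\Big). \tag{3.1}$$

*Proof.* **The case $d=2$.** We have $u\in SBV(Q)$ and $J_u\subset S$. Let $O$ be the rotation by $\pi/2$. By (A),
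$$\nabla u=\omega O+G,\qquad \|G\|_1\le C\|e(u)\|_p,$$
where the scalar function $\omega$ is constant on each $P_j$.

The map $\Phi(y)=y/(\alpha+|y|)$ is $C^1$ and bounded by $1$. Its derivative is symmetric, with eigenvalues $(\alpha+|y|)^{-1}$ and $\alpha(\alpha+|y|)^{-2}$. Set $V=\operatorname{sign}(\omega)\Phi(u)$ in $Q$ and $V=0$ outside $Q$. Then $V\in SBV(\mathbb R^2;\mathbb R^2)$, and
$$J_V\subset S\cup\bigcup_j\partial^*P_j,\qquad \nabla V=|\omega|\,D\Phi(u)\,O+\operatorname{sign}(\omega)\,D\Phi(u)\,G\quad\text{in }Q .$$

Since $V$ has compact support, $DV(\mathbb R^2)=0$. Hence $|\int\nabla V|\le2\mathcal H^1(J_V)$. Multiply on the right by $O^T$ and take the trace. This gives
$$\int_Q\frac{|\omega|}{\alpha+|u|}\le\int_Q|\omega|\operatorname{tr}D\Phi(u)\le C\,\mathcal H^1(J_V)+\frac C\alpha\|G\|_1 .$$
Now $\mathcal H^1(J_V)\le C(1+\mathcal H^1(S))$ and $|\nabla u|\le\sqrt2|\omega|+|G|$, so (3.1) follows.

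**The case $d\ge3$.** Fix $i\ne j$, and let $z$ denote the other $d-2$ coordinates. Let $u^z=(u_i,u_j)$, regarded as a function of $(x_i,x_j)$, and let $S^z$ be the corresponding slice of $S$. By the coarea formula for rectifiable sets, $S^z$ is a relatively closed planar crack for a.e. $z$, and $\int\mathcal H^1(S^z)\,dz\le\mathcal H(S)$.

The strain $e(u^z)$ is a submatrix of $e(u)$, and $|u^z|\le|u|$. Integrating the planar inequality in $z$ and using Hölder's inequality, we bound $\int_Q|\nabla u^z|/(\alpha+|u|)$ by the right side of (3.1). Every entry of $\nabla u$ occurs in $\nabla u^z$ for some pair $i\ne j$. Summing over the pairs finishes the proof. ∎

**Corollary 5.** Let $w\in GSBD^p(Q)$ and $\alpha>0$, and put $I=1+\mathcal H(J_w)+\|e(w)\|_p/\alpha$.

(a) For every $\beta>\alpha$ there is a set $F$ of finite perimeter such that $\{|w|<\alpha\}\subset F\subset\{|w|\le\beta\}$ up to Lebesgue-null sets, and
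$$\mathcal H(Q\cap\partial^*F\setminus J_w)\le\frac{C\,I}{\log(\beta/\alpha)} .$$

(b) If $|w|\le\alpha$, then $|Dw|(Q)\le C\alpha I$.

For $p=2$, part (b) is contained in [Fr, Theorem 2.7].

*Proof.* Take $w_k$ and $S_k$ from (B).

(a) The function $|w_k|$ is locally Lipschitz in $Q\setminus S_k$. By the coarea formula and (3.1),
$$\int_\alpha^\beta\mathcal H(\{|w_k|=s\}\setminus S_k)\,\frac{ds}{2s}\le CI+o(1).$$
Choose $s_k\in(\alpha,\beta)$ with $\mathcal H(\{|w_k|=s_k\}\setminus S_k)\le 2CI/\log(\beta/\alpha)+o(1)$.

The boundary in $Q$ of $F_k=\{|w_k|<s_k\}\setminus S_k$ lies in $S_k\cup\{|w_k|=s_k\}$. So the perimeters are bounded, and a subsequence converges in $L^1$ to a set $F$. This set satisfies the stated inclusions.

The functional $F\mapsto\mathcal H(Q\cap\partial^*F\setminus J_w)$ is lower semicontinuous, as one sees by approximating $J_w$ from inside by compact sets. Since $\mathcal H(S_k\setminus J_w)\to0$, the estimate follows.

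(b) Define $\Phi$ on $\mathbb R^d$ by the same formula as above. By (3.1), $|D(\Phi\circ w_k)|(Q)\le CI+o(1)$. Hence $|D(\Phi\circ w)|(Q)\le CI$. Finally, $|\Phi\circ w|\le\frac12$, and $\Phi^{-1}$ is $4\alpha$-Lipschitz on $\overline B_{1/2}$. ∎

## 4. Limits of cracks and jump transfer

For a crack $\Gamma$, a ball $B$ of radius $r$ and a half-space $\Pi$, put
$$\mathsf c(\Gamma;B,\Pi)=\inf_F\Big\{r^{1-d}\,\mathcal H(B\cap\partial^*F\setminus\Gamma)+r^{-d}\,|B\cap(F\triangle\Pi)|\Big\}.$$
The infimum is over sets of finite perimeter in $B$.

Given a crack $K$, for $\mathcal H$-a.e. $x\in K$ let $\Pi_x$ be a half-space bounded by the approximate tangent plane at $x$. We say that $(\Gamma_n)$ **screens** $K$ if
$$\lim_{r\to0}\limsup_{n\to\infty}\mathsf c(\Gamma_n;B_r(x),\Pi_x)=0\qquad\text{for }\mathcal H\text{-a.e. }x\in K. \tag{4.1}$$
The choice of side is irrelevant. The property persists if we enlarge the $\Gamma_n$ or pass to a subsequence. It is a pointwise relative of the $\sigma$-convergence of Giacomini and Ponsiglione [GP].

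**Lemma 6.**

(a) If $\sup_n\mathcal H(\Gamma_n)<\infty$ and $(\Gamma_n)$ screens $K$, then $\mathcal H(K\setminus\Gamma)\le\liminf\mathcal H(\Gamma_n\setminus\Gamma)$ for every crack $\Gamma$.

(b) If $\sup_n\mathcal H(\Gamma_n)<\infty$, a countable union of screened cracks is a screened crack. A crack contained in every $\Gamma_n$ is screened.

(c) Let $\Gamma_n(t)$ be nondecreasing in $t\in[0,T]$. After passing to one subsequence, the following holds for every $t$: a crack screened by some further subsequence of $(\Gamma_n(t))$ is screened by the whole sequence.

*Proof.* (a) Fix an open set $U$. Pass to a subsequence that attains $\liminf\mathcal H(\Gamma_n\cap U)$ and satisfies $\mathcal H\llcorner\Gamma_n\overset*\rightharpoonup\mu$.

Let $x$ satisfy (4.1), and let $r_k\to0$. Choose $n_k$ so large that $\mathsf c(\Gamma_{n_k};B_{r_k}(x),\Pi_x)\to0$ and
$$\mathcal H(\Gamma_{n_k}\cap B_{r_k}(x))\le\mu(\overline B_{r_k}(x))+r_k^d .$$
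After rescaling, almost optimal sets converge to a half-ball. Lower semicontinuity of the perimeter shows that the upper $(d-1)$-density of $\mu$ at $x$ is at least $1$.

By [AFP, Theorem 2.56], $\mathcal H(K\cap U)\le\mu(U)\le\liminf\mathcal H(\Gamma_n\cap U)$. Now let $U$ be the complement of a compact subset of $\Gamma$ of almost full measure.

(b) The tangent planes of two cracks agree a.e. on their intersection, so finite unions are screened. By (a), their measures are uniformly bounded. Hence countable unions are cracks, and they are screened for the same reason.

Suppose $K\subset\Gamma_n$ for all $n$. Almost every $x\in K$ lies on a $C^1$ hypersurface $\Sigma$ with $\mathcal H(B_r(x)\cap\Sigma\setminus K)=o(r^{d-1})$. Take $F$ to be one side of $\Sigma$.

(c) The function $t\mapsto\mathsf c(\Gamma_n(t);B,\Pi)$ is nonincreasing and bounded by $|B_1|$. It changes by at most $r^{-d}|B\cap(\Pi\triangle\Pi')|$ when $\Pi$ is replaced by $\Pi'$. By Helly's theorem and a diagonal argument, along a subsequence it converges for all $t$, all $\Pi$, and all balls with rational centre and radius.

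Insert such a ball between $B_r(x)$ and $B_{2r}(x)$. Restricting competitors to the smaller balls gives
$$\limsup_n\mathsf c(\Gamma_n(t);B_r(x),\Pi)\le2^d\liminf_n\mathsf c(\Gamma_n(t);B_{2r}(x),\Pi).$$
This implies (c). ∎

The logarithmic gain enters in the next statement.

**Proposition 7.** Let $(u_n)\subset GSBD^p(\Omega')$ be bounded and satisfy (2.1), with $u\in GSBD^p(\Omega')$. Then a subsequence of $(J_{u_n})$ screens $J_u$.

*Proof.* Pass to a subsequence with $|e(u_n)|^p\,dx+\mathcal H\llcorner J_{u_n}\overset*\rightharpoonup\mu$. For $\mathcal H$-a.e. $x\in J_u$ the following hold.

- There is $M<\infty$ such that $\mu(x+r\overline Q)\le Mr^{d-1}$ for small $r$ [AFP, Theorem 2.56].
- The function $u$ has approximate limits $u^+\ne u^-$ at $x$ from $\Pi_x$ and from $\Pi_x^c$, respectively.
- Some $P_j$ has density one at $x$ relative to $\Pi_x$, and density one or zero relative to $\Pi_x^c$ [AFP, Theorem 4.17].

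Fix such $x$ and $j$. Let $\beta=\frac12|u^+-u^-|$ and $0<\alpha<\beta$.

By (2.1), $|u_n-a_n^j-u^+|$ converges a.e. to the function $h$ that equals $|u-u^+|$ on $P_j$ and $+\infty$ elsewhere. The sets $\Pi_x\cap\{h\ge\alpha\}$ and $\Pi_x^c\cap\{h\le\beta\}$ have density zero at $x$.

On $Q$ define $w_{n,r}(y)=(u_n-a_n^j)(x+ry)-u^+$. For small $r$,
$$\limsup_n\mathcal H(J_{w_{n,r}})\le M,\qquad \limsup_n\|e(w_{n,r})\|_p^p\le Mr^{p-1}.$$
Let $F_{n,r}$ be given by Corollary 5(a). By Fatou's lemma and the density statement for $h$,
$$\lim_{r\to0}\limsup_n\big|Q\cap\big(F_{n,r}\triangle(\Pi_x-x)\big)\big|=0 .$$
Therefore
$$\limsup_{r\to0}\limsup_n\mathsf c(J_{u_n};B_r(x),\Pi_x)\le\frac{C(1+M)}{\log(\beta/\alpha)} .$$
Let $\alpha\to0$. ∎

**Corollary 8.** For every bounded sequence in $\mathcal A(g)$ there are a subsequence and $u\in\mathcal A(g)$ such that $e(u_n)\rightharpoonup e(u)$ in $L^p$ and $(J_{u_n})$ screens $J_u$.

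We call such a $u$ a *cluster point*.

*Proof.* Apply (C). If $|P_j\setminus\Omega|>0$, then $a_n^j$ converges on a set of positive measure, and hence converges to a rigid motion $a$. By (2.1), there is at most one such $j$. Replace $a_n^j$ by $0$ and $u$ by $u+a\chi_{P_j}$. Then (2.1) persists, $e(u)$ is unchanged, and $u\in\mathcal A(g)$. Now apply Proposition 7. ∎

Next we move jumps onto the boundaries of the sets $F$, following [FL]. As in [CFS], we apply (E) on the two sides of a jump.

**Proposition 9.** Suppose that the cracks $\Gamma_n\subset\overline\Omega$ screen $K$. For every $\phi\in\mathcal A(g)$ there are $\phi_n\in\mathcal A(g)$ with
$$|\{\phi_n\ne\phi\}|+\|e(\phi_n)-e(\phi)\|_p+\mathcal H\big((J_{\phi_n}\setminus\Gamma_n)\setminus(J_\phi\setminus K)\big)\to0. \tag{4.2}$$

*Proof.* Subtracting $g$, we may assume $g=0$. Let $S=J_\phi\cap K\subset\overline\Omega\cap\Omega'$, and fix $\varepsilon\in(0,\frac14)$. Constants $C$ do not depend on $\varepsilon$.

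**Claim.** For $\mathcal H$-a.e. $x\in S$, all small $r$, and all $n$ large depending on $x$ and $r$, there is $\psi\in\mathcal A(0)$ that equals $\phi$ outside a compact subset of $B=B_r(x)$ and satisfies
$$\int_B|e(\psi)|^p\le C_\varepsilon\int_B|e(\phi)|^p,\qquad \mathcal H(B\cap J_\psi\setminus\Gamma_n)\le C\varepsilon r^{d-1}. \tag{4.3}$$

We may assume that (4.1) holds at $x$ and that $\partial\Pi_x$ is the approximate tangent plane of $J_\phi$. If $x\in\partial\Omega$, we may also assume that $\Omega$ blows up to $\Pi_x$. Take $r$ so small that $\overline B\subset\Omega'$, and $\overline B\subset\Omega$ if $x\in\Omega$.

*Sobolev functions on the two sides.* Let $U^+\subset\Pi_x$ and $U^-\subset\Pi_x^c$ be the two components of $\{y\in B:\operatorname{dist}(y,\partial\Pi_x)>\varepsilon^2r\}$. Then $\mathcal H(J_\phi\cap U^\pm)=o(r^{d-1})$.

Apply (E) in $U^\pm$. Subtract a rigid motion, use Korn's inequality and Sobolev extension, and add the rigid motion back. This gives $v^\pm\in W^{1,p}(B)$ with
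$$|U^\pm\cap\{v^\pm\ne\phi\}|=o(r^d),\qquad\int_B|e(v^\pm)|^p\le C_\varepsilon\int_B|e(\phi)|^p .$$
If $x\in\partial\Omega$, we take $v^-=0$, which has the same properties.

*The separating set.* For small $r$ and large $n$, (4.1) gives a set $F$ with
$$\mathcal H(B\cap\partial^*F\setminus\Gamma_n)\le\varepsilon^2r^{d-1},\qquad |B\cap(F\triangle\Pi_x)|\le\varepsilon^2r^d .$$
Let $F'=F\cap\Omega$ and $B'=B_{(1-\varepsilon)r}(x)$. We assert that
$$|B\cap(F'\triangle\Pi_x)|\le2\varepsilon^2r^d,\qquad\mathcal H(B'\cap\partial^*F'\setminus\Gamma_n)\le C\varepsilon r^{d-1}. \tag{4.4}$$

Only the second bound, for $x\in\partial\Omega$, needs proof. We have $\partial^*F'\subset\partial^*F\cup(F^1\cap\partial\Omega)$. Take $\zeta\in C_c^1(B;[0,1])$ with $\zeta=1$ on $B'$ and $|\nabla\zeta|\le2/(\varepsilon r)$. The trace inequality for $\zeta\chi_F$ in the exterior of $\Omega$ gives
$$\mathcal H(B'\cap F^1\cap\partial\Omega)\le C\,\mathcal H(B\cap\partial^*F\setminus\overline\Omega)+\frac C{\varepsilon r}|B\cap F\setminus\Omega|\le C\varepsilon r^{d-1}.$$
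Here we used $\Gamma_n\subset\overline\Omega$. This proves (4.4).

*Gluing.* Put $w=v^+\chi_{F'}+v^-\chi_{B\setminus F'}$. The set $Z=B\cap\{w\ne\phi\}$ has measure at most $C\varepsilon^2r^d$. By Fubini's theorem there is $\rho\in((1-2\varepsilon)r,(1-\varepsilon)r)$ with
$$\mathcal H(\partial B_\rho(x)\setminus Z^0)\le C\varepsilon r^{d-1}.$$
Let $\psi=w$ in $B_\rho(x)$ and $\psi=\phi$ elsewhere. Then $\psi\in\mathcal A(0)$, and
$$B\cap J_\psi\subset(B'\cap\partial^*F')\cup(\partial B_\rho(x)\setminus Z^0)\cup(J_\phi\cap B\setminus B_\rho(x)).$$
For small $r$ the last set has measure at most $C\varepsilon r^{d-1}$, because $J_\phi$ has density one at $x$. The Claim follows.

*Covering.* Since $|S|=0$, there is an open set $U\supset S$ in $\Omega'$ with $|U|<\varepsilon$ and $(1+C_\varepsilon)\int_U|e(\phi)|^p<\varepsilon^p$. By the Vitali–Besicovitch theorem, there are finitely many balls $B_i\subset U$ as in the Claim, with disjoint closures, such that
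$$\mathcal H\Big(S\setminus\bigcup_iB_i\Big)<\varepsilon,\qquad r_i^{d-1}\le C\,\mathcal H(S\cap B_i).$$
For large $n$, modify $\phi$ in each $B_i$ as in the Claim. By (4.3), the quantity in (4.2) is then at most $C\varepsilon(1+\mathcal H(S))$. A diagonal argument in $\varepsilon$ concludes the proof. ∎

**Proof of Theorem 2.** By Proposition 7 with the trivial partition, every subsequence of $(J_{u_n})$ has a further subsequence that screens $J_u$. Along it, by Proposition 9, the infimum over $\phi_n\in\mathcal A(g)$ of the quantity in Theorem 2 tends to zero. Hence this infimum tends to zero along the whole sequence. ∎

## 5. Proof of Theorem 1

Write $\mathcal W(\xi)=\int_\Omega W(x,\xi(x))\,dx$. This functional is Lipschitz on bounded subsets of $L^p$. For fixed $\eta\in L^p$,
$$\mathcal W(\xi+s\eta)=\mathcal W(\xi)+s\langle D\mathcal W(\xi),\eta\rangle+o(s)\quad\text{as }s\to0, \tag{5.1}$$
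uniformly for $\xi$ in bounded subsets of $L^p$.

To see this, split $\Omega$ according to whether $|\xi|\le L$. On $\{|\xi|\le L\}$, use the continuity of $D_\xi W(x,\cdot)$ and dominated convergence. On the remaining set, the error is at most $C|s|\,\|\eta\|_{L^p(\{|\xi|>L\})}$, and this norm tends to zero uniformly as $L\to\infty$.

**Step 1: the discrete scheme.** For every crack $\Gamma$, the functional $E(v)+\mathcal H(J_v\setminus\Gamma)$ has a minimizer in $\mathcal A(g(t))$. Indeed, a minimizing sequence is bounded, and any cluster point is a minimizer by (D) and Lemma 6(a).

Take partitions $(t_n^k)_k$ of $[0,T]$ with mesh tending to zero. Set $u_n^0=u^0$ and $\Gamma_n^0=\Gamma_0\cup J_{u^0}$. Inductively, let $u_n^k$ minimize $E(v)+\mathcal H(J_v\setminus\Gamma_n^{k-1})$ in $\mathcal A(g(t_n^k))$, and put $\Gamma_n^k=\Gamma_n^{k-1}\cup J_{u_n^k}$. Then
$$E(u_n^k)\le E(v)+\mathcal H(J_v\setminus\Gamma_n^k)\qquad\text{for all }v\in\mathcal A(g(t_n^k)). \tag{5.2}$$

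If $t_n^k$ is the last node not exceeding $t$, define
$$u_n(t)=u_n^k+g(t)-g(t_n^k),\qquad\Gamma_n(t)=\Gamma_n^k,\qquad \vartheta_n(t)=\langle D\mathcal W(e(u_n(t))),e(\dot g(t))\rangle .$$
We set $\dot g(t)=0$ where the derivative does not exist.

Testing (5.2) with $v=g(t_n^k)$ bounds $\|e(u_n(t))\|_p$ uniformly. Thus $|\vartheta_n(t)|\le C\|e(\dot g(t))\|_p$. Between nodes, the total energy has derivative $\vartheta_n$. At nodes it cannot increase, by minimality. Therefore
$$E(u_n(t))+\mathcal H(\Gamma_n(t))\le\mathcal E(0)+\int_0^t\vartheta_n\,ds\le C. \tag{5.3}$$
Pass, once and for all, to the subsequence given by Lemma 6(c).

**Step 2: convergence of the elastic energy.** Fix $t$. Let $K$ be screened by $(\Gamma_n(t))$, and let $\phi\in\mathcal A(g(t))$. Take $\phi_n$ from Proposition 9 and test (5.2) with $\phi_n-g(t)+g(t_n^k)$. We obtain
$$\limsup_nE(u_n(t))\le E(\phi)+\mathcal H(J_\phi\setminus K). \tag{5.4}$$

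Let $\tilde u$ be a cluster point of $(u_n(t))$ along a subsequence $(n')$. By Lemma 6(c), the whole sequence $(\Gamma_n(t))$ screens $J_{\tilde u}$. Take $\phi=\tilde u$ and $K=J_{\tilde u}$ in (5.4), and use (D):
$$\limsup_nE(u_n(t))\le E(\tilde u)\le\liminf_{n'}E(u_{n'}(t)).$$
Every subsequence has a cluster point. It follows that
$$\lim_nE(u_n(t))=E(\tilde u)\quad\text{for every cluster point }\tilde u. \tag{5.5}$$

**Step 3: the evolution.** Let $\vartheta=\limsup_n\vartheta_n\in L^1(0,T)$. For each $t>0$, choose a subsequence along which $\vartheta_n(t)\to\vartheta(t)$, and let $u(t)$ be a cluster point of it. Put $u(0)=u^0$.

The sequence $(\Gamma_n(t))$ screens $\Gamma_0$ and every $J_{u(s)}$ with $s\le t$. By Lemma 6, countable unions of these sets are screened and have uniformly bounded measure. Let $\Gamma(t)$ be such a union of maximal measure.

Then assertion 1 holds. Assertion 2 follows from (5.4) with $K=\Gamma(t)$ and from (5.5). Moreover,
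$$\mathcal H(\Gamma(t))\le\liminf_n\mathcal H(\Gamma_n(t)). \tag{5.6}$$

**Step 4: the power.** Fix $t$, and put $\xi=e(u(t))$ and $\eta=e(\dot g(t))$. Along the subsequence defining $u(t)$, apply (D) to $u_n(t)+s\dot g(t)$. By (5.1) and (5.5),
$$\mathcal W(\xi+s\eta)\le\mathcal W(\xi)+s\vartheta(t)+o(s).$$
Since $s$ may have either sign, $\vartheta(t)=\langle D\mathcal W(e(u(t))),e(\dot g(t))\rangle$.

**Step 5: energy balance.** By (5.3), (5.5), (5.6) and Fatou's lemma,
$$\mathcal E(t)\le E(u(t))+\limsup_n\mathcal H(\Gamma_n(t))\le\mathcal E(0)+\int_0^t\vartheta\,ds. \tag{5.7}$$

For $s<t$, test assertion 2 at time $s$ with $u(t)-g(t)+g(s)$. This gives
$$\mathcal E(t)-\mathcal E(s)\ge E(u(t))-E\big(u(t)-g(t)+g(s)\big)\ge-C\int_s^t\|e(\dot g)\|_p .$$
So $\mathcal E$ is the sum of a nondecreasing function and an absolutely continuous one. In particular, $\mathcal E(t)-\mathcal E(0)\ge\int_0^t\mathcal E'$.

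Divide the first inequality by $t-s$ and let $s\uparrow t$. By Step 4, $\mathcal E'(t)\ge\vartheta(t)$ for a.e. $t$. Hence equality holds throughout (5.7). This proves assertion 3. Together with (5.6), it gives $\mathcal H(\Gamma_n(t))\to\mathcal H(\Gamma(t))$. The bulk energies converge by (5.5). ∎

## 6. Proof of Theorem 3

We remove almost rigid pieces one at a time, charging each new cut to the piece removed.

Let $\varepsilon=\theta/30$ and $J=J_u$. Fix $\delta>0$ and put $\Lambda=m(\|e(u)\|_p+\delta)^{-p}$. For $R\subset\Omega$ of finite perimeter, define the measure
$$\sigma_R(A)=\mathcal H(A\cap\partial^*R)+2\mathcal H(A\cap J\cap R^1)+\Lambda\int_{A\cap R}|e(u)|^p,$$
and its mass $\|R\|=\sigma_R(\mathbb R^d)$. Then $\|\Omega\|\le3m$.

For a finite Caccioppoli partition of $R$, let $N=R^1\cap\bigcup_P\partial^*P\setminus J$ be the set of new cuts. By [AFP, Theorem 4.17],
$$\sum_P\sigma_P=\sigma_R+2\,\mathcal H\llcorner N. \tag{6.1}$$

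Say that $P\subset R$ can be *peeled off* $R$ if $\mathcal H(R^1\cap\partial^*P\setminus J)\le\varepsilon\|P\|$. In that case
$$\|R\setminus P\|\le\|R\|-(1-2\varepsilon)\|P\|. \tag{6.2}$$
Thus finitely many successive peelings of a set $R_0$ give a partition, including the last remainder, with
$$\sum_P\|P\|\le(1+4\varepsilon)\|R_0\|,\qquad\mathcal H(N)\le2\varepsilon\|R_0\|. \tag{6.3}$$

If $|R|>0$, let $h$ be the largest radius of a ball at least half filled by $R$. Then $h^d\le C|R|$. Every $P\subset R$ fills less than half of each ball of radius $2h$. Apply Poincaré's inequality to $\chi_P$ in these balls and integrate over the centres. With a dimensional constant $C_1\ge1$, this gives
$$|P|\le C_1h\,\mathcal H(\partial^*P)\qquad\text{for }P\subset R. \tag{6.4}$$

Call $R$ *thin* if $|R|\le C_1\delta\|R\|$. Call it *$M$-regular* if $\sigma_R(B_r(x))\le Mr^{d-1}$ for all $x$ and all $r\ge\delta$. The same bound then holds for closed balls.

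**Lemma 10.** If $R$ is $M$-regular and not thin, one can peel off a set $P$ with $|P|\ge c\delta^d$ on which
$$|u-a|^p\le C|R|^{(p-1)/d}/\Lambda$$
for some rigid motion $a$. The constants depend only on $d,p,M,\varepsilon$.

*Proof.* Since $R$ is not thin, (6.4) gives $h>\delta$. Translate and dilate the independent variable so that the ball defining $h$ becomes $B_1$. We keep the names of the sets, and let $w$ be the transform of $u\chi_R$, extended by zero. With $\tau^p=h^{p-1}/\Lambda$, regularity gives
$$\mathcal H(J_w\cap B_r)+\tau^{-p}\int_{B_r}|e(w)|^p\le Mr^{d-1}\qquad(r\ge1). \tag{6.5}$$

Cover $B_1$ by grid cubes $q\subset B_2$ of small side $\rho$. The cubes with $|R\cap q|<2^{-d-2}|q|$ contain a part of $R$ of volume at most $|B_1|/4$. The cubes with $\mathcal H(J_w\cap q)>\eta\rho^{d-1}$ have total volume at most $2^{d-1}M\rho/\eta$.

Choose $\eta$ small, and then $\rho$ small. Since $|R\cap B_1|\ge|B_1|/2$, some cube is of neither kind. In that cube, apply (E), the Korn–Poincaré inequality and Chebyshev's inequality. We obtain a rigid motion $a$ and constants $c_0,C_2>0$ with
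$$|R\cap B_2\cap\{|w-a|<C_2\tau\}|\ge c_0 .$$

Let $\kappa=\varepsilon/(2C_1)$, and fix $L>2$ with $c_0\exp(\kappa(L-2))>|B_L|$. Apply Corollary 5(a) to $w-a$ on $(-L,L)^d$, with $\alpha=C_2\tau$ and $\beta=C_3\tau$. By (6.5), if $C_3$ is large enough, the resulting set $F$ satisfies
$$\mathcal H(B_L\cap\partial^*F\setminus J_w)\le\kappa c_0 .$$

The function $f(r)=|F\cap R\cap B_r|$ satisfies $f(2)\ge c_0$ and $f(L)\le|B_L|$. By the choice of $L$, we have $f'(r)\le\kappa f(r)$ on a subset of $(2,L)$ of positive measure. For a.e. such $r$, the set $P=F\cap R\cap B_r$ satisfies $\mathcal H(\partial^*P\cap\partial B_r)\le f'(r)$.

Since $J_w\cap R^1=J\cap R^1$, the rescaled form of (6.4) gives
$$\mathcal H(R^1\cap\partial^*P\setminus J)\le\kappa c_0+\kappa|P|\le2\kappa|P|\le\varepsilon\,\mathcal H(\partial^*P).$$
Also $|P|\ge c_0$, and $|w-a|\le C_3\tau$ on $P$. Scaling back proves the lemma. ∎

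Call the pieces given by Lemma 10 *rigid*.

Let $M_0=\mathcal H(\partial B_1)/\varepsilon$. If $\sigma_R(B_r(x))>M_0r^{d-1}$, then $R\cap B_r(x)$ can be peeled off $R$, because its new boundary lies in $\partial B_r(x)$.

We now decompose an arbitrary set in two rounds. Every piece peeled off has mass at least $c\delta^{d-1}$; for rigid pieces this follows from the isoperimetric inequality. By (6.2), both rounds terminate.

**Round 1.** Let $R$ denote the current remainder. As long as some ball of radius $r\in\{\delta,2\delta,4\delta,\dots\}$ has $\sigma_R(B_r(x))>M_0r^{d-1}$, choose one with the smallest such radius and peel off $P=R\cap B_r(x)$.

If $r=\delta$, then $P$ is thin. Otherwise $P$ is $M_1$-regular, with $M_1=C(d)M_0\ge M_0$. Indeed,
$$\sigma_P\le\sigma_R\llcorner B_r(x)+\mathcal H\llcorner\partial B_r(x).$$
Each ball of radius $s\in[\delta,r]$ is covered by boundedly many balls whose radius is dyadic, smaller than $r$, and in $[s/2,s]$. The minimality of $r$ therefore gives the required bound for $s\le r$. It also gives $\|P\|\le M_1r^{d-1}$, which covers $s>r$. The last remainder is $M_1$-regular by the same covering argument.

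**Round 2.** Start from each $M_1$-regular set $R_0$ produced in Round 1. As long as the remainder $R$ is not thin, proceed as follows.

- If some ball of radius $r\ge\delta$ has $\sigma_R(B_r(x))>2M_1r^{d-1}$, peel off $D=R\cap B_r(x)$ and call it *deferred*.
- Otherwise $R$ is $2M_1$-regular, and we peel off a rigid piece.

Let $N$ be the set of new cuts in $R_0$. For a deferred piece, (6.1) and the regularity of $R_0$ give
$$\|D\|\le\sigma_{R_0}(\overline B_r(x))+\mathcal H(N\cap\partial^*D)\le\tfrac12\|D\|+\mathcal H(N\cap\partial^*D).$$
Almost every point of $N$ borders exactly two pieces. Hence, by (6.3),
$$\sum_D\|D\|\le4\mathcal H(N)\le8\varepsilon\|R_0\| .$$

**Iteration.** The two rounds split any set $R$ into finitely many rigid, thin and deferred pieces. Their total mass is at most $(1+4\varepsilon)^2\|R\|\le(1+9\varepsilon)\|R\|$. The deferred pieces have total mass at most $8\varepsilon(1+4\varepsilon)\|R\|\le\frac12\|R\|$.

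Repeat both rounds on every deferred piece. Each deferred piece has mass at least $2M_1\delta^{d-1}$, so none is left after finitely many repetitions. Thus $R$ splits into rigid and thin pieces of total mass at most $(1+18\varepsilon)\|R\|$.

**Conclusion.** First cut $\Omega$ by a cubic grid of side $\ell=d|\Omega|/(\varepsilon m)$. By averaging over translations, we may assume that the cuts have area at most $\varepsilon m$. Apply the above decomposition in each cell.

By (6.1), the resulting finite partition of $\Omega$ satisfies
$$\sum_P\mathcal H(\Omega\cap\partial^*P\setminus J)\le(1+18\varepsilon)(\|\Omega\|+2\varepsilon m)-\|\Omega\|\le2\theta m, \tag{6.6}$$
and $\sum_P\|P\|\le5m$. The thin pieces have total volume at most $5C_1m\delta$. On each rigid piece,
$$|u-a|\le C(\ell^{p-1}/\Lambda)^{1/p}\le C(\|e(u)\|_p+\delta)/m. \tag{6.7}$$

Order the pieces by volume and let $\delta\to0$. By [AFP, Theorem 4.19 and Remark 4.20], a subsequence converges to a Caccioppoli partition $(P_j)$. Estimate (6.6) passes to the limit by lower semicontinuity. It counts each interface twice, so it gives the first assertion of Theorem 3.

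If $|P_j|>0$, the approximating pieces are rigid for small $\delta$. By (6.7), their rigid motions are uniformly bounded on sets whose measure is bounded below. A subsequence of these motions therefore converges to some $a_j$. After a diagonal extraction, we obtain
$$\|v\|_\infty\le\alpha:=C\|e(u)\|_p/m .$$

If $\alpha=0$, we are done. Otherwise, apply Corollary 5(b), on a cube containing $\overline\Omega$, to $v_k=\sum_{j\le k}(u-a_j)\chi_{P_j}$. Since $\mathcal H(J_{v_k})\le2m$ and $m\ge\mathcal H(\partial\Omega)$, this gives $|Dv_k|(\Omega)\le C\|e(u)\|_p$. Let $k\to\infty$. ∎
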